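# A monotone counterexample to the positive rates conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a two-state, translation-invariant, finite-range probabilistic cellular automaton on $\mathbb Z$ that is monotone, has all transition probabilities arbitrarily close to $1/2$, and has more than one stationary distribution. The non-uniqueness survives every sufficiently small perturbation of the transition probabilities. Thus monotonicity and a uniform Doeblin condition in every coordinate do not imply stability, even in one dimension.

## 1. Introduction

Kamihigashi and Stachurski [13] unified the two standard routes to stability of a Markov chain, Doeblin minorization and monotone mixing. Their criterion asks that chains started from any two states can be put in either order, in bounded time, with probability bounded below. On compact spaces with a least and a greatest element, this is necessary and sufficient for stability in the Kolmogorov metric [12]. See [3] for further developments.

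For chains with infinitely many interacting coordinates, mixing is usually available only one coordinate at a time. The basic question is whether monotonicity turns this local mixing into global stability.

A *probabilistic cellular automaton* (PCA) on $\{0,1\}^{\mathbb Z}$ is given by a function $\pi:\{0,1\}^{2r+1}\to[0,1]$. Given $\eta_{t-1}$, the spins $\eta_t(x)$ are independent and equal $1$ with probability
$$\pi_x(\eta_{t-1}):=\pi\big(\eta_{t-1}(x-r),\dots,\eta_{t-1}(x+r)\big).$$
It is *monotone*, or *attractive*, if $\pi$ is increasing. It has *positive rates* if $0<\pi<1$, which is Doeblin's condition in each coordinate. The positive rates conjecture asserted that one-dimensional systems with positive rates are ergodic. The main known results are these.

- In dimension two, Toom [16] found monotone non-ergodic PCA with positive rates.
- In dimension one, Gray proved ergodicity for attractive nearest-neighbour spin systems [10]. He also treated discrete-time monotone nearest-neighbour rules, such as noisy majority vote [11].
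- Toom's mechanism, a monotone rule that erodes islands of both phases, has no one-dimensional analogue [6, 7].
- Cirel'son [1] obtained one-dimensional memory with a rule that varies in space and time.
- Gács [4, 5] refuted the general conjecture. His construction uses a very large alphabet and is not monotone.

Recent ergodicity theorems for other special classes appear in [8, 15]. To my knowledge, the monotone finite-range case has remained open. We settle it for PCA.

**Theorem.** *For every $\delta\in(0,1/4)$ there exist an integer $r$, an increasing function*
$$\pi:\{0,1\}^{2r+1}\to[\tfrac12,\tfrac12+\delta],$$
*a number $\varepsilon>0$, and an increasing event $\mathcal A$ depending on finitely many spins, with the following property. Let $(\eta_t)$ be any Markov chain on $\{0,1\}^{\mathbb Z}$ whose spins are updated conditionally independently, with*
$$\big|\mathbb P(\eta_t(x)=1\mid\eta_{t-1})-\pi_x(\eta_{t-1})\big|\le\varepsilon .$$
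*Then, for all $t\ge0$,*
$$\mathbb P(\eta_t\in\mathcal A\mid\eta_0\equiv0)\le\delta,\qquad \mathbb P(\eta_t\in\mathcal A\mid\eta_0\equiv1)\ge1-\delta .$$

The perturbed chain need not be monotone or homogeneous. Taking Cesàro limits shows that every PCA rule within $\varepsilon$ of $\pi$ has at least two stationary distributions. In particular, the monotone rules $\pi+\theta$ have coexisting phases for a whole interval of biases $\theta$. Grouping spins into blocks gives a nearest-neighbour monotone example on the partially ordered alphabet $\{0,1\}^r$.

The range $r$ is enormous. The proof uses discrete time and does not settle the corresponding question for continuous-time spin systems.

**Idea of the proof.** A monotone rule is poorly suited to maintaining a fixed hierarchical pattern, because the all-ones configuration contains every translate of that pattern. We therefore let the noise build the hierarchy afresh all the time.

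Rare random *seeds* grow into finite monotone circuits. Each circuit reads older circuits nearby, computes, broadcasts, and expires, so damaged structure never needs repair. The circuits of level $j$ jointly simulate the larger and more reliable circuits of level $j+1$. They also produce rarer seeds by detecting exact coincidences of existing ones. Each level copies one memory bit from the level above, so the bit seen at the bottom can be traced back to the initial condition.

Hierarchical simulation comes from Gács [4, 5], and the use of self-reference with growing scales follows [5, 2]. We also use majority restoration [17], dual-rail monotone circuits [9], and the idea of superimposed codes [14]. No theorem from these papers is needed. The only outside results used are Hoeffding's inequality, the Chinese remainder theorem, and Kleene's recursion theorem.

Sections 3–5 give the deterministic passage from level $j$ to level $j+1$. Section 6 bounds the probability of faults. Section 7 defines $\pi$ and proves the theorem.

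## 2. Scales

We may assume $\delta\le10^{-8}$. Put $\lambda=2^{1/10}$ and $\kappa=40/(\lambda-1)=557.3\ldots$. Levels are indexed by $j\ge J$. All estimates hold for $J$ sufficiently large, uniformly in $j\ge J$. Define
$$K_j=2^j,\quad R_j=2^{\lceil\lambda^j\rceil},\quad H_j=K_j^{10},\quad L_j=R_j^{20},\quad N_j=R_j^{24}.$$
The units of space and time are
$$X_J=2^{\lceil\kappa\lambda^J\rceil},\quad T_J=K_J,\quad X_{j+1}=H_jL_jX_j,\quad T_{j+1}=K_j^4H_jL_jT_j .$$
The area $A_j=X_jT_j$ satisfies $\log_2A_j=\kappa\lambda^j+O(j^2)$.

When $j$ is fixed we omit it, and **a prime always refers to level $j+1$**. We repeatedly use
$$K'=2K,\qquad R'=R^{\lambda+o(1)},\qquad K^{O(1)}\le2^{j^3}=R^{o(1)},\qquad R^{O(1)}=2^{o(K)}.$$

A *site* is a point $z=(x,t)\in\mathbb Z^2$, with time $t(z)=t$. Put $|z|=\max(|x|/X,|t|/T)$, and let $B(z,\cdot)$ denote closed balls in this norm. Distances are in this norm unless stated otherwise. Write $[\xi,\theta]=(\xi X,\theta T)$, and set
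$$\mathbf u=[H,0],\qquad\mathbf a=[0,K^2H],\qquad\mathbf s=[10H,0].$$
Thus $[1,0]'=L\mathbf u$ and $[0,1]'=K^2L\mathbf a$.

We run two arguments in parallel. *Case 0* concerns the initial state $0$, and *case 1* the initial state $1$. Fix $t_0=-3K_J^3$.

## 3. Networks and programs

### Networks

A *network* of level $j$ has gates $0,\dots,N-1$, divided consecutively into $R^2$ layers of $R^{22}$ gates. The last gate $\mu$ is the *memory gate*. The network reads sets $Y_k\subset\mathbb Z^2$, $j<k\le2j$, called *streams*.

Given values $\psi(v,g)\in\{0,1\}$ for all sites $v$ and gates $g$, define $\Phi(v,g)\in\{0,1\}$ as follows.

- An *input gate* $g$ has a stream $k$ and a nonempty *test set* $Q(g)$, contained in $B(-i\mathbf s,1)$ for some $0\le i<K$. Here $\Phi(v,g)=1$ iff $Y_k$ meets $v+Q(g)$.
- Any other gate has two sets $W_1(g),W_2(g)$ of *wires* $(w,\tilde g)$. Here $\Phi(v,g)=1$ iff each set contains a wire with $\psi(v-w,\tilde g)=1$.

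A wire is either *internal*, with $w=0$ and $\tilde g$ in an earlier layer, or *external*, with
$$w=[\xi,\theta],\qquad|\xi|\le10K,\qquad K^2-3\le\theta\le2K^2+3. \tag{1}$$
Input gates have no wires. The other gates include binary AND and arbitrary OR.

An *environment* consists of the streams and a set $E$ of faulty sites. In case 1 it also includes a set $V$ of *nodes*, such that every site outside $E$ is within distance $1$ of $V$.

- A *0-solution* is a $\psi$ that equals $0$ at times $\le t_0$ and satisfies $\psi\le\Phi$ at all sites outside $E$.
- A *1-solution* is a $\psi$ that equals $1$ at times $\le t_0$ and satisfies $\psi\ge\Phi$ on $V\setminus E$.

Redundancy will correct the faults outside the set
$$F=\{z: B(z,K^{13})\text{ contains }K/4\text{ points of }E\text{ at mutual distances}>K^6\}.$$

### Programs

A *program* of level $j$ has finitely many *fields* and *rules*. A *token* $(f,z,\ell)$ consists of a field, a site, and a *label* $\ell\in\mathbb Z^2$ with $\|\ell\|_\infty\le2^{K/4}$. Each stream has an input field $I_k$, which is the output of no rule. The *input tokens* are $(I_k,y,0)$ for $y\in Y_k$.

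A *port* is a pair $(f,m)$, where the *lag* $m$ is an integer in $[K^2,2K^2]$. Given a set $\Theta$ of tokens, this port is *jammed at $z$* if $\Theta$ has two distinct $f$-tokens in $B(z-[0,mH],4H)$.

A rule has:

- an output field $f$ and a direction $e\in\{-1,0,1\}$;
- a partial map $\varphi$ on labels;
- two *driver* fields, equal unless otherwise specified, whose ports have lag $K^2$;
- optionally a *guard*, consisting of a port $(\tilde f,m)$ and a predicate $\chi$.

The rule *produces* $(f,z,\varphi(\ell))$ from $\Theta$ if the following hold.

**(D)** In each driver field, $\Theta$ has the token with site $z-\mathbf a-e\mathbf u$ and label $\ell$.

**(G)** If there is a guard, $\Theta$ has a token $(\tilde f,\tilde z,\tilde\ell)$ with $\tilde z\in B(z-[0,mH],H)$ for which $\chi(\ell,\tilde\ell,\tilde z-z)$ is true.

The rule *allows* this token if (D) and (G) hold after deleting the requirement on each port that is jammed at $z$. If both driver ports are jammed at $z$, it allows every $f$-token at $z$, with any label.

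- A *0-run* is a set $\Theta$ with no tokens at times $\le t_0-T$, in which every token outside $F$ is an input token or is allowed by a rule.
- A *1-run* is a set $\Theta$ containing all tokens at times $\le t_0-T$, and all input tokens and produced tokens outside $F$.

## 4. A network that runs a program

Consider a program with at most $R^{20}K^{O(1)}$ fields and rules.

### Encoding

A *mark* is a pair $(q,\gamma)$ with $2\le q\le K$ and $\gamma\in(\mathbb Z/q)^4$. The marks of a token $(f,z,\ell)$ are the residues of $(z,\ell)$, one for each $q$. A set of marks is *complete* if it contains a mark for every $q$.

We have $\operatorname{lcm}(2,\dots,K)\ge\binom K{K/2}\ge2^{K/2}$. Hence the marks of a token determine its site and label, provided it lies in a known ball of radius $K^{13}$.

A *register* is a group of gates, one for each mark. At site $v$, its gate $(q,\gamma)$ represents the mark $(q,\gamma+(v,0))$. A register thus holds a set of marks. Copying marks between sites is a translation-invariant wiring, since it shifts residues by the displacement $w$.

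### Construction

We keep $K$ copies of the computation, with copy $i\in\{0,\dots,K-1\}$ displaced by $i\mathbf s$. There is an output register $O(i,f)$ for each copy and field.

*Transport.* For each port $(f,m)$ and each pair of copies $i,\tilde\imath$, put $w=[10(i-\tilde\imath),m]$. Let $C_0=O(\tilde\imath,f)$. For $1\le h\le H$, a register $C_h$ at $v$ takes the union of $C_{h-1}$ over $B(v-w,3)$. These wires satisfy (1), and
$$Hw=(i-\tilde\imath)\mathbf s+[0,mH].$$
The *port register* for $(i,f,m)$ takes the marks that occur in $C_H$ for at least $K/2$ values of $\tilde\imath$. It uses monotone threshold circuits of size $K^{O(1)}$.

*Evaluation.* For each rule and copy $i$, let $M_d$ be the intersection of the two driver port registers, and let $M_g$ be the guard port register. A monotone circuit at $v$ computes an output set of marks with the following properties. References to $M_g$ are omitted if there is no guard.

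1. The output is empty unless $M_d$ and $M_g$ are complete.
2. Suppose $M_d$ is exactly the set of marks of a token with site $z_0\in B(v,K^{13})$ and label $\ell$. Its *candidate* is $(f,z_0+\mathbf a+e\mathbf u,\varphi(\ell))$, provided this is defined and lies in $B(v-i\mathbf s,1)$. The output is contained in the candidate's marks, and is empty if there is no candidate.
3. Suppose there is a candidate, and $M_g$ is exactly the set of marks of a token in $B(v,K^{13})$. The output consists of all the candidate's marks if that token satisfies (G), and is empty otherwise.

To build this circuit, suppose a Turing machine $\mathcal T$ computes, within $R$ steps, the candidate's marks from $M_d$ and the truth of (G) from $(M_d,M_g)$. Section 5 supplies $\mathcal T$.

Represent each of the two computations by its tableau, with one gate for every time, tape cell and possible content, including the head state. Each gate is an OR of ANDs of gates in the preceding row. In the first row, represent "this mark is absent" by the OR of the other marks with the same modulus. Feed the fixed cells from the gate "$M_d$ is complete". The tableau is then monotone, and it is exact when each input has one mark per modulus.

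Finally, AND the outputs of the first tableau with the answer of the second and with the completeness gates. This gives properties 1–3.

*Outputs.* The register $O(i,f)$ takes the union of the outputs of all rules with output field $f$. The register $O(i,I_k)$ uses input gates to take the marks of the input tokens of stream $k$ in $B(v-i\mathbf s,1)$.

The program has a distinguished field $\mathrm{Mem}$. The gate $\mu$ is the OR of all gates in the port registers $(0,\mathrm{Mem},m)$. Unused gates have empty wire sets.

This construction has depth $O(R)$ and width $R^{21}K^{O(1)}$, so it fits in a network of level $j$.

**Lemma 1.** *Let $\psi$ be a $\beta$-solution of this network, where $\beta\in\{0,1\}$. There is a $\beta$-run $\Theta$ such that the following holds whenever $B(v,K^{14})$ misses $E$.*

- *Case 0: if $\psi(v,\mu)=1$, then $\Theta$ has a $\mathrm{Mem}$-token in $B(v,K^{13})$.*
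- *Case 1: if $v\in V$ and $\Theta$ has a $\mathrm{Mem}$-token in $B(v-[0,mH],H)$ for some lag $m$, then $\psi(v,\mu)=1$.*

*Proof.* Call $v$ *healthy* if $B(v,K^9)$ misses $E$. Fix a healthy $v$, a copy $i$ and a lag $m$. For each $\tilde\imath$, with $w$ as above, consider the *cone* and the *base*
$$\bigcup_{h=0}^HB(v-hw,3h),\qquad B(v-Hw,4H).$$
Call $\tilde\imath$ *clean* if both miss $E$. All sites of $B(v-Hw,3H)$ are then healthy.

*Claim: if $v$ is within $K^{12}$ of a site outside $F$, then more than $K/2$ copies are clean.*

By the definition of $F$, the faults in all the cones and bases are covered by fewer than $K/4$ balls of radius $K^6$. Each ball meets at most one base, since the centres of the bases are $10H$ apart.

Put $d=i-\tilde\imath$. A point $v-[\xi,\theta]$ of the cone satisfies $|\xi-10dh|\le3h$ and $|\theta-mh|\le3h$ for some $h$. Therefore
$$|\xi|\le\theta,\qquad|\xi-10d\theta/m|\le4\theta/m.$$
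If the point is a fault, then $\theta>K^9$. So two faults in different cones, with times within $2K^6$, have spatial distance at least $2\theta/m-K^6>2K^6$. The faults in one ball thus spoil at most one cone and one base. This proves the claim.

**Case 1.** Put $(f,z,\ell)$ in $\Theta$ if, for every $i$, the register $O(i,f)$ holds its marks at every healthy node in $B(z+i\mathbf s,1)$. This includes all input tokens and all tokens at times $\le t_0-T$.

Let $z\notin F$, and let $v\in B(z+i\mathbf s,1)$ be a healthy node. Suppose $\Theta$ has an $f$-token at $\tilde z\in B(z-[0,mH],H)$. For a clean $\tilde\imath$, put $y=\tilde z+\tilde\imath\mathbf s$. We construct nodes $v=v_0,\dots,v_H$ with
$$|v_{h+1}-(v_h-w)|\le3,\qquad|v_h-(H-h)w-y|\le H-h+1.$$
Given $v_h$, move $v_h-w$ by at most $2$ to a site within $H-h-1$ of $y+(H-h-1)w$. That site is in the cone, hence outside $E$. Choose $v_{h+1}$ to be a node within distance $1$ of it.

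All these nodes are in the cone, and $v_H\in B(y,1)$ is healthy. The token's marks therefore travel along them to $C_H$ at $v$. By the claim, they enter the port register.

This proves the assertion about $\mu$. Together with property 3 and monotonicity, it also shows that $\Theta$ contains every token produced at $z$.

**Case 0.** Define $\Theta$ recursively in time. It has no tokens at times $\le t_0-T$. At later times it consists of all tokens in $F$, all input tokens, and all allowed tokens. We prove by induction on $t(v)$:

(∗) If $v$ is healthy, every mark in $O(i,f)$ at $v$ belongs to an $f$-token of $\Theta$ in $B(z,1)$, where $z=v-i\mathbf s$.

This is clear for $t(v)\le t_0$ and for input fields. It is also clear if $B(z,1)\subset F$, because every mark belongs to some token in $B(z,1)$.

Otherwise the claim applies. Every mark in a port register $(i,\tilde f,m)$ then comes from at least one clean copy. Trace it back through the cone and apply the induction hypothesis. We find that it belongs to an $\tilde f$-token of $\Theta$ in
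$$B(z-[0,mH],3H+1). \tag{2}$$
Consequently, each port is either jammed throughout $B(z,1)$, or its register is contained in the marks of at most one token of $\Theta$ in (2).

Consider a rule with nonempty output at $v$. If both driver ports are jammed throughout $B(z,1)$, all $f$-tokens there are allowed. Otherwise, completeness forces $M_d$ to be exactly the marks of one token. Its site and label occur in each driver field whose port is not so jammed.

By property 2, the output is contained in the candidate's marks. Either the guard port is jammed, or properties 1 and 3 give (G). So the candidate is allowed, which proves (∗). The assertion about $\mu$ follows from (2). ∎

## 5. A program that simulates the next network

Put
$$n=10K^4L,\qquad\hat n=K^{12}L,\qquad\mathbf b=K^3\mathbf a=[0,K^{15}].$$
Thus $n\mathbf a=[0,10K^2]'$ and $\hat n\mathbf a=[0,K^{10}]'$. Stream $j+1$ will supply the nodes of the next level. Streams $j+2,\dots,2j$ are passed on, and two new streams are created.

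### The rules

**Sources.** For $j<k\le2j$, the *source field* of stream $k$ is $I_k$.

For $k\in\{2j+1,2j+2\}$, pass $I_{k-10}$ through a chain of $K^3$ new fields, each driven by the previous one. The source field of stream $k$ has two drivers: $I_{k-10}$ and the last field of this chain. These rules have direction $0$, no guard, and $\varphi$ defined only at $0$, with $\varphi(0)=0$. They detect pairs of points that differ by exactly $\mathbf b$.

**Grids.** A *step in direction $e$* is a rule with that direction and with $\varphi(\xi,h)=(\xi+e,h+1)$, restricted to a specified set of output labels. The *seed* of a token at $z$ with label $(\xi,h)$ is $z-\xi\mathbf u-h\mathbf a$. Steps preserve seeds.

Let $n_k=n$ for $k=j+1$, and $n_k=\hat n$ for $j+2\le k\le2j+2$. A label $(\xi,h)$ for stream $k$ has *class $e$* if
$$1\le h<n_k,\qquad|\xi-e|\le h-1,\qquad\xi-eh\in R\mathbb Z.$$
For $1\le h<n_k$, the field $\mathrm{Grid}(k,e,h)$ receives unguarded steps in direction $e$, restricted to labels $(\xi,h)$ of class $e$. There is one such rule for each driver $\mathrm{Grid}(k,\tilde e,h-1)$. When $h=1$, the driver is the source field. Each rule is duplicated with output field $\mathrm{Grid}(k,e)$.

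A source token with label $0$ generates all these labels. Indeed, since $R$ is even, the predecessor of a class $e$ label either has class $e$ or lies on the boundary $|\xi|=h$. Boundary labels other than $(0,0)$ have class $\pm1$.

**Gates.** Write a gate of level $j+1$ as $g=cR^{10}+\rho$, with $0\le\rho<R^{10}$. Call $c$ its *column* and $\rho$ its *track*. We have $c\le R^{17}$, and gates in earlier layers have strictly smaller columns. Put
$$h_c=n-K^2L+2cR.$$
Column $c$ has the following labels:

- *latch labels* $(cR,h)$ for $cR<h\le h_c$, which have class $0$;
- for $e=\pm1$, *ray labels* $(cR+ed,h_c+d)$ for $1\le d<n-h_c$, which have class $e$.

They are used in fields $\mathrm{Latch}(\rho,\alpha)$, $\alpha\in\{1,2\}$, and $\mathrm{Ray}(\rho,e)$. Such a token *belongs to* $(v,g)$, where $v$ is its seed plus $n\mathbf a$, and $g$ is determined by its column and track.

The following rules are steps, restricted to latch or ray output labels as appropriate. There is one for every choice of the indices shown.

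| Rule | Direction | Driver | Output | Guard port |
|---|---|---|---|---|
| Keep | $0$ | $\mathrm{Grid}(j+1,0)$ | $\mathrm{Latch}(\rho,\alpha)$ | $(\mathrm{Latch}(\rho,\alpha),K^2)$ |
| Hear | $0$ | $\mathrm{Grid}(j+1,0)$ | $\mathrm{Latch}(\rho,\alpha)$ | $(\mathrm{Ray}(\tilde\rho,\tilde e),m)$ |
| Read | $0$ | $\mathrm{Grid}(j+1,0)$ | $\mathrm{Latch}(\rho,\alpha)$ | $(\mathrm{Grid}(k,1),m)$, $k\ge j+2$ |
| Launch | $e$ | $\mathrm{Latch}(\rho,1)$ and $\mathrm{Latch}(\rho,2)$ | $\mathrm{Ray}(\rho,e)$ | none |
| Carry | $e$ | $\mathrm{Grid}(j+1,e)$ | $\mathrm{Ray}(\rho,e)$ | $(\mathrm{Ray}(\rho,e),K^2)$ |

Suppose the output belongs to $(v,g)$.

- Keep and Carry require the guard token to have the same site and label as the driver.
- Hear requires the guard token to be a ray token belonging to some $(\tilde v,\tilde g)$ with $(v-\tilde v,\tilde g)\in W_\alpha(g)$.
- In Read, the domain of $\varphi$ is restricted to columns for which $g$ is an input gate for stream $k$. The guard token's seed $y$ must satisfy $y+\hat n\mathbf a\in v+Q(g)$.
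- Launch is restricted to the output labels $(cR+e,h_c+1)$.

These predicates depend only on the labels and the relative position of the tokens, as required.

**Memory.** The field $\mathrm{Mem}(1)$ has one rule, with direction $0$, driven by the right-moving ray field of the track of $\mu'$. Its map $\varphi$ is defined only on the last right-moving ray label of the column of $\mu'$, where it equals $0$.

For $2\le h\le n$, the field $\mathrm{Mem}(h)$ is driven by $\mathrm{Mem}(h-1)$ in all three directions, with $\varphi(0)=0$. For $n/2\le h\le n$, these rules are duplicated with output $\mathrm{Mem}$. No memory rule has a guard.

There are $R^{20}K^{O(1)}$ fields and rules in total. The driver relation between fields is acyclic: latches and rays sustain themselves only through guards.

### Closing the definitions

Network $j$ uses $\mathcal T$, and the rules evaluated by $\mathcal T$ refer to network $j+1$. We now remove this circularity.

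The list of fields and rules, with their outputs, drivers, directions and ports, is explicit and does not depend on network $j+1$. Given this list and the transition table of a machine, Section 4 specifies a network. Name each gate by its tuple of indices: register type, field or rule, copies, lag, hop, mark, and position in a threshold circuit or tableau. Number these tuples in mixed radix within each layer.

The kind of a gate, its stream, and membership in $W_\alpha(g)$ or $Q(g)$ are then decided by table look-ups and arithmetic on $O(K)$-digit integers. This takes time polynomial in $K$ and **does not involve running the machine**. Consequently $\varphi$, $\chi$, and the Chinese remainder decoding are computable in time polynomial in $K$ from the transition table.

By the recursion theorem, there is a machine $\mathcal T$ that performs these computations using its own table. It receives $J$, $\log_2X_J$, $j$, the rule number and the copy number in the fixed input cells, so it does not depend on $J$. Its running time is $K^{O(1)}<R$. This defines all the networks and programs.

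### The next environment

For $k\le2j$ put $Y_k^*=Y_k$. For the two new streams put
$$Y_k^*=\big(\bar Y\cap(\bar Y+\mathbf b)\big)+\mathbf a. \tag{3}$$
In case 1, $\bar Y=Y_{k-10}$. In case 0,
$$\bar Y=Y_{k-10}\cup\{z:B(z,K^{14})\text{ contains two points of }Y_{k-10}\}.$$

Two distinct sites *conflict* if their difference is $\xi\mathbf u+h\mathbf a$, with $\xi,h$ real, and $\xi-eh$ is within $9$ of $R\mathbb Z$ for some $e\in\{-1,0,1\}$.

Let $j+2\le k\le2j+2$. In **case 0**, define
$$\begin{aligned}Y_k'&=(Y_k^*+\hat n\mathbf a)\cup\{y:B'(y,K^{13})\text{ meets }F\text{ or contains two points of }Y_k^*\},\\E'&=\{v:B'(v,K^5)\text{ meets }F\text{ or contains two conflicting points of }Y_{j+1}\}.\end{aligned}$$
In **case 1**, define $V'=Y_{j+1}+n\mathbf a$ and
$$\begin{aligned}Y_k'&=\{y\in Y_k^*+\hat n\mathbf a:B'(y,K^{13})\text{ misses }F\},\\E'&=\{v:B'(v,K^5)\text{ meets }F\text{ or }B'(v,1)\text{ misses }V'\}.\end{aligned}$$

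Call $v$ *wrong* for a $\beta$-solution $\psi$ if $\psi(v,\mu)\ne\beta$ and, when $\beta=1$, also $v\in V$. Wrong sites have time greater than $t_0$.

**Lemma 2.** *For every $\beta$-solution $\psi$ of level $j$, there is a $\beta$-solution $\psi'$ of level $j+1$, in the environment just defined, with the following property. Suppose $z$ is wrong for $\psi$, $B(z,K^{14})$ misses $E$, and $B'(z,K^5)$ misses $E'$. Then some $v\in B'(z,K^5)$ with $t(v)<t(z)$ is wrong for $\psi'$.*

*Proof.* Let $\Theta$ be the run from Lemma 1.

**Case 1.** Put $\psi'(v,g)=1$ iff all ray tokens belonging to $(v,g)$ are in $\Theta$. These tokens have times at most $t(v)-T$, so $\psi'=1$ at times $\le t_0$.

Let $v\in V'\setminus E'$, and suppose $\Phi'(v,g)=1$. The whole grid with seed $v-n\mathbf a$ lies in $B'(v,K^5)$, so it is in $\Theta$. The latch sites of $(v,g)$ lie on a vertical line. They begin before time $t(v)-9K^2T'$ and end no earlier than $t(v)-T'$.

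Say that a token is *caught* if it is within spatial distance $H$ of this line, no earlier than the first latch site, and at least one step $\mathbf a$ before the last. A caught token lies in $B(z_1-[0,mH],H)$ for some lag $m$ and some latch site $z_1$ other than the first. To see this, take the first latch site at least one step later than the token. There are three ways in which a token is caught.

- *An internal wire with value 1.* Its source has column $\tilde c<c$. The source's right-moving ray reaches column $c$ with second label coordinate $h_{\tilde c}+(c-\tilde c)R\le h_c-R$. That token is caught.

- *An external wire with value 1.* By (1) at level $j+1$, its source site $\tilde v$ is between $(4K^2-3)T'$ and $(8K^2+3)T'$ earlier than $v$. Its rays lie in the time interval $[t(\tilde v)-T',t(\tilde v)]$. They travel at least $(K^2-2)L$ steps in each direction, and the line is at most $(20K+1)L$ steps away. One of their tokens is caught.

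- *A point $y+\hat n\mathbf a\in Y_k'\cap(v+Q(g))$, where $g$ is an input gate for stream $k$.* By the definition of $Y_k'$, the source token at $y$ and its whole grid are in $\Theta$. Choose an integer $\xi$ so that $y+\xi\mathbf u$ is within spatial distance $H$ of the line. Then $|\xi|=O(K^{11}L)\le\hat n/4$. Choose $h\equiv\xi\pmod R$ within $R$ of $\hat n-n/2$. The class $1$ token with label $(\xi,h)$ is caught.

Thus Hear or Read sets both latches of $(v,g)$. Keep, Launch and Carry then produce all its ray tokens. So $\psi'$ is a 1-solution.

Now let $z$ be as in the statement. Choose $v\in V'\cap B'(z-[0,8K^2]',1)$. Suppose $\psi'(v,\mu')=1$. Then there is a $\mathrm{Mem}(1)$-token at a site $z_1$ with $t(z_1)=t(v)$ and $|z_1-v|'\le K^2+1$. It generates $\mathrm{Mem}$-tokens at all sites
$$z_1+\xi\mathbf u+(h-1)\mathbf a,\qquad n/2\le h\le n,\quad|\xi|\le h-1.$$
One of them, with $h=(0.8+o(1))n$, lies in $B(z-[0,mH],H)$ for some lag $m$. Lemma 1 gives $\psi(z,\mu)=1$, a contradiction. So $v$ is wrong.

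**Case 0.** Put $\psi'(v,g)=1$ iff some ray token belonging to $(v,g)$ is in $\Theta$. This vanishes at times $\le t_0$. Fix $v\notin E'$.

*Step 1: the fields simulating the gates are not jammed.* Consider $I_{j+1}$, the grid fields of stream $j+1$, and the latch and ray fields. Call a token in one of these fields *proper* if its seed is in $Y_{j+1}$ and its label is one of those specified for that field. For $I_{j+1}$, the label must be $0$.

Two distinct proper tokens of the same field in $B'(v,K^5/2)$ are more than $8H$ apart in the level $j$ norm. If their seeds coincide, their labels differ either in $h$ or by at least $R$ in $\xi$. If their seeds differ and the tokens were within $8H$, those seeds would conflict and lie in $B'(v,K^5)$.

Define the *rank* of a field as the length of its longest chain of drivers. For the fields under consideration it is at most $n+2$. The ball that determines jamming of a driver port is within level $j+1$ distance $4/L$ of the output site.

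By induction on $d$, all tokens of $\Theta$ in these fields of rank at most $d$, lying in $B'(v,K^5/2-4d/L)$, are proper. Indeed, their driver ports see only proper tokens and so are not jammed. Each token therefore comes from a proper driver by a step.

Since $4(n+2)/L\le41K^4$, no port of these fields is jammed in $B'(v,K^5/5)$.

*Step 2: Read is sound.* Suppose Read allows a latch token of $(v,g)$. Its driver is not jammed, so $g$ is an input gate for the relevant stream $k$. We claim that $Y_k'$ meets $v+Q(g)$.

Suppose not, and choose $y\in v+Q(g)$. Then $B'(y,K^{13})$ misses $F$ and contains at most one point of $Y_k^*$. We first show that every source token of stream $k$ in $B'(y,K^{13}/2)$ has its site in $Y_k^*$ and has label $0$. This is immediate for $k\le2j$.

For a new stream, consider a source token at $z_1+\mathbf a$. There are two possibilities for its delayed driver.

- The ball $B(z_1-\mathbf b,K^{14}-1)$ contains at most one point of $Y_{k-10}$. Apply induction along the delay chain, losing $4H$ of radius per step and $4K^{13}$ in total. The delayed port is not jammed, and it has a token at $z_1$ only if $z_1-\mathbf b\in Y_{k-10}$.
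- Otherwise, $B(z_1-\mathbf b,1)\subset\bar Y$.

The same alternatives hold for the other driver, with $0$ in place of $\mathbf b$. Hence $z_1+\mathbf a\in Y_k^*$. A nonzero label would require both ports to be jammed. That would give $B(z_1+\mathbf a,1)\subset Y_k^*$, which is excluded.

Now repeat the induction of Step 1 from the source field, losing at most $4\hat n/L=4K^{12}$ of radius. All grid tokens of stream $k$ in $B'(y,K^{13}/4)$ have their specified labels and a single common seed in $Y_k^*$. Since $|v-y|'\le K^{12}$, the guard port of Read is not jammed. Its predicate then says that $Y_k^*+\hat n\mathbf a$ meets $v+Q(g)$, a contradiction.

*Step 3: the gate inequalities.* Suppose $\psi'(v,g)=1$. By Step 1, we can trace a ray token back through Carry and Launch to both latches. We can trace each latch back through Keep to Hear or Read.

Hear supplies a wire $(v-\tilde v,\tilde g)\in W_\alpha(g)$ with $\psi'(\tilde v,\tilde g)=1$. Read was treated in Step 2. Hence $\Phi'(v,g)=1$, and $\psi'$ is a 0-solution.

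*Step 4: memory.* Let $z$ be as in the statement. Lemma 1 gives a $\mathrm{Mem}$-token in $B(z,K^{13})$. A token allowed by a memory rule at a site $z_1$ has a token of its driver field in $B(z_1-\mathbf a,4H)$, whether or not the port is jammed.

Tracing back, we find a $\mathrm{Mem}(1)$-token in $B'(z,41K^4)$, earlier than $z$ by at least $K^2T'$. Its driver port is not jammed, by Step 1 applied at $z$. Its driver is therefore the last right-moving ray token of some $(v,\mu')$. This $v$ is wrong, lies in $B'(z,K^5)$, and has the same time as the $\mathrm{Mem}(1)$-token. ∎

## 6. The probability of faults

The environments will be functions of independent uniform variables $U(z)\in[0,1]$, $z\in\mathbb Z^2$. For a random set $\Gamma$, write
$$\|\Gamma\|=\sup_z\mathbb P\big(\Gamma\text{ meets }B(z,1)\big).$$

Set $s_k=(\kappa-0.1)\lambda^k$, so that $s_k=2s_{k-10}$. Put $\epsilon_k=10^{-6}$ for $J\le k\le2J$, and $\epsilon_k=\epsilon_{k-10}+\lambda^{-k/3}$ for $k>2J$. Then $\epsilon_k\le10^{-5}$ for all $k$. Define
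$$p_k^\pm=2^{-s_k(1\mp\epsilon_k)}.$$
The formula for $A_k$ gives
$$R_k^{0.09}\le A_kp_k^-\le A_kp_k^+\le R_k^{0.11}. \tag{4}$$

Let $\Omega$ denote any factor of size $2^{O(\lambda^j)}$. For $k\in\{2j+1,2j+2\}$ we have $s_k\lambda^{-k/3}/\lambda^j\to\infty$, and hence
$$p_k^+\ge\Omega\,(p_{k-10}^+)^2,\qquad p_k^-\le(p_{k-10}^-)^2/\Omega. \tag{5}$$

Call an environment of level $j$ *good* if it satisfies the following conditions.

**(I1)** The event $z\in E$ is determined by $U$ on $B(z,K^5)$. The event $z\in Y_k$ is determined by $U$ on $B(z,K^{13})$.

**(I2)** $\|E\|\le R^{-1/2}$.

**(I3)** For $j<k\le2j$ there are random sets $Z_k,D_k$ such that, with $p=p_k^+$,
$$\|D_k\|\le2^{j^3}A\,(p^{3/2}+Ap^2),$$
and the following holds.

- In case 0, $Y_k\subset Z_k\cup D_k$. Also $\mathbb P(z\in Z_k)\le p$, and $\mathbb P(z,\tilde z\in Z_k)\le p^2$ for $z\ne\tilde z$.
- In case 1, $Y_k\supset Z_k\setminus D_k$. Also $\mathbb P(z\in Z_k)\ge p_k^-$, and every $X_k\times T_k$ rectangle meets $Z_k$ with probability at least $1-1/R_k$.

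**Lemma 3.** *If the environment of level $j$ is good, so is the environment of level $j+1$.*

*Proof.* Membership of $z$ in $F$ or $Y_k^*$ is determined by $U$ on $B(z,2K^{15})\subset B'(z,1/3)$. Condition (I1) at level $j+1$ follows from the definitions.

*Uncorrected faults.* Cover $B(z,K^{13}+1)$ by at most $K^{27}$ unit balls. If $F$ meets $B(z,1)$, then $E$ meets $K/4$ of these balls at mutual distances exceeding $K^6-4$. These events are independent by (I1). Thus, for every $k\le2j+2$,
$$\|F\|\le(K^{27}R^{-1/2})^{K/4}\le2^{-K}\le(p_k^+)^2. \tag{6}$$

*New streams.* Let $k\in\{2j+1,2j+2\}$. We show that $Y_k^*$ has a decomposition as in (I3) at level $j$. Write $p=p_{k-10}^+$, so that $\|D_{k-10}\|\le\Omega p^{3/2}$.

In case 0, union bounds give, for $z\ne\tilde z$,
$$\mathbb P(z\in\bar Y)\le\Omega p,\qquad\mathbb P(z,\tilde z\in\bar Y)\le\Omega p^{3/2}.$$
Membership in $\bar Y$ is determined within radius $2K^{14}$, whereas $|\mathbf b|=K^{15}$. Hence $\mathbb P(z\in Y_k^*)\le\Omega p^2$. We also have
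$$\mathbb P(z+\mathbf a,\ \tilde z+\mathbf a\in Y_k^*)\le\Omega p^3. \tag{7}$$
If $|z-\tilde z|\le K^{15}/3$, this follows from independence of the events for $\{z,\tilde z\}$ and $\{z-\mathbf b,\tilde z-\mathbf b\}$. Otherwise, assume $t(\tilde z)\le t(z)$ and use independence at the three sites $z$, $z-\mathbf b$, $\tilde z-\mathbf b$.

Let $Z_k$ consist of the points of $Y_k^*$ with no other point of $Y_k^*$ within level $j+1$ distance $1$. Let $D_k=Y_k^*\setminus Z_k$. By (5) and (7),
$$\mathbb P(z\in Z_k)\le p_k^+,\qquad\|D_k\|\le\Omega p^3\le(p_k^+)^{3/2}.$$
Two sites within level $j+1$ distance $1$ cannot both be in $Z_k$. For more distant sites, their memberships in $Y_k^*$ are independent. This gives the pair bound.

In case 1, take $Z_k=Y_k^*$ and $D_k=\emptyset$. We have
$$\mathbb P(z\in\bar Y)\ge p_{k-10}^--\Omega p^{3/2}\ge p_{k-10}^-/2.$$
Independence and (5) give $\mathbb P(z\in Z_k)\ge p_k^-$. An $X_k\times T_k$ rectangle contains $A_k/A'$ sites whose memberships are independent. Since $A'=R_k^{o(1)}$, (4) shows that it misses $Z_k$ with probability at most $\exp(-R_k^{0.08})$.

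*Passing on the streams.* For $j+2\le k\le2j+2$, put $Z_k'=Z_k+\hat n\mathbf a$. Let $D_k'$ be the set of $y$ for which $B'(y,K^{13})$ meets $F\cup D_k$ or, in case 0, contains two points of $Z_k$. The inclusions required in (I3) follow from the definition of $Y_k'$. With $p=p_k^+$, a union bound and (6) give
$$\|D_k'\|'\le K^{27}\frac{A'}A\big(\|D_k\|+p^2\big)+K^{54}(A'p)^2\le2^{(j+1)^3}A'(p^{3/2}+A'p^2).$$
This proves (I3).

*Faults of the next level.* Put $p=p_{j+1}^+$. By (4), $A'p\le R^{0.12}$. Also $A/A'\le R^{-40}$ and $p\le R^{-500}$. The probability that $F\cup D_{j+1}$ meets $B'(z,2K^5)$ is therefore at most
$$R^{o(1)}\big((A'p)p^{1/2}+(A'p)^2A/A'\big)\le R^{-1}.$$

In case 0, a fraction $O(1/R)$ of each row of this ball conflicts with a given site. So the ball contains two conflicting points of $Z_{j+1}$ with probability at most
$$K^{O(1)}(A'p)^2/R\le R^{-0.7}.$$

In case 1, every ball $B'(v-n\mathbf a,1)$ with $v\in B'(z,1)$ contains one of a bounded number of fixed $X'\times T'$ rectangles. The probability that any of these rectangles misses $Z_{j+1}$ is $O(1/R')$.

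In both cases $\|E'\|'\le(R')^{-1/2}$, which is (I2). ∎

## 7. The automaton

It remains to implement the network of level $J$ with binary spins. In this section, parameters without subscripts refer to level $J$. Put
$$h_*=3K^3,\qquad\Delta=\frac{\delta}{h_*+1},\qquad\varepsilon=\Delta/8.$$

### Definition of the rule

A *name* is a gate $g$ or a stream index $k\in\{J+1,\dots,2J\}$, the two kinds being regarded as distinct. A *type* is a name together with an *age* $h\in\{0,\dots,h_*\}$. Its *weight* is $\omega=h_*+1-h$. There are at most $NK^4$ types.

Greedily choose an increasing sequence of nonnegative integers whose positive differences are all distinct. Its first $m$ terms lie in $[0,m^3]$. Assign to the types disjoint sets $\Pi\subset[0,N^{10}]$, each consisting of $N^2$ terms of this sequence. For $J\le k\le2J$, let $\Sigma_k$ consist of its first $\lceil s_k\rceil$ terms.

A *symbol* is a type placed at a site $(x,t)$. Its *pattern* is $(x+\Pi)\times\{t\}$. Because the differences are distinct, the patterns of two distinct symbols share at most one site. A symbol of weight $\omega$ is *visible* if the fraction of ones in its pattern is at least
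$$\tfrac12+\Delta(\omega-\tfrac12).$$

The configuration at time $t-1$ determines which symbols are *due* at $v=(x,t)$.

1. A symbol of age $h\ge1$ is due iff the symbol with the same name and age $h-1$ is visible at $(x,t-1)$.
2. The symbol $(k,0)$ is due iff $\eta_{t-1}=1$ on $x+\Sigma_k$.
3. The symbol $(g,0)$ is due iff $\eta_{t-1}=1$ on $x+\Sigma_J$ and gate $g$ evaluates to $1$.

In item 3, the gates are evaluated layer by layer, with the following inputs. An external wire $(w,\tilde g)$ carries $1$ iff $(\tilde g,h)$ is visible at $v-w+(0,h)$. A tested site $y$ counts as a point of stream $k$ iff $(k,h)$ is visible at $y-[0,2]+(0,h)$. In both cases $h$ is chosen to make the time $t-1$, and it lies in $\{0,\dots,h_*\}$.

Finally, define
$$\pi_x(\eta_{t-1})=\tfrac12+\Delta\cdot\max\{\text{weights of due symbols whose patterns contain }(x,t)\},$$
with $\max\emptyset=0$. This rule is increasing, translation invariant and of finite range. It takes values in $[\frac12,\frac12+\delta]$.

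For $\beta\in\{0,1\}$, let $\eta^\beta_t\equiv\beta$ for $t\le0$. For $t\ge1$, put
$$\eta^0_t(x)=\mathbf 1\{U(x,t)\le\pi_x(\eta^0_{t-1})+\varepsilon\},\qquad\eta^1_t(x)=\mathbf 1\{U(x,t)\le\pi_x(\eta^1_{t-1})-\varepsilon\}.$$
Construct any chain in the theorem from the same uniforms. By monotonicity of $\pi$, it stays below $\eta^0$ when started from $0$, and above $\eta^1$ when started from $1$. It therefore suffices to study $\eta^0$ and $\eta^1$.

### Decoding symbols

Let $\Gamma_k^0$ be the set of $(x,t)$ such that $U\le\frac12+2\delta$ on $(x+\Sigma_k)\times\{t-1\}$. Define $\Gamma_k^1$ in the same way with threshold $\frac12-\delta$. Since $\delta\le10^{-8}$,
$$\mathbb P(z\in\Gamma_k^0)\le p_k^+/2,\qquad\mathbb P(z\in\Gamma_k^1)\ge p_k^-.$$
Distinct translates of $\Sigma_k$ share at most one point, so $\mathbb P(z,\tilde z\in\Gamma_k^0)\le(p_k^+)^2$ for $z\ne\tilde z$. Disjoint translates give independent events, and $\Sigma_k$ has diameter $R_k^{o(1)}$. By (4), each $X_k\times T_k$ rectangle therefore meets $\Gamma_k^1$ with probability at least $1-1/R_k$.

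Call a symbol *regular* if, for each threshold $\theta=\frac12+\Delta\omega\pm\varepsilon$ with $\omega\in\{0,\dots,h_*+1\}$, the fraction of its pattern on which $U\le\theta$ is within $\Delta/8$ of $\theta$. By Hoeffding's inequality, a symbol is irregular with probability at most $\exp(-N)$.

Call a site $(x,t)$ *bad* if the rectangle
$$\{(\tilde x,\tilde t):|\tilde x-x|\le N^{11},\ t-h_*\le\tilde t\le t\}$$
contains the site of an irregular symbol, or more than $R$ points of $\Gamma_J^0$.

This rectangle has at most $R^{265}$ sites, and $p_J^+\le R^{-500}$. A translate of $\Sigma_J$ meets at most $\lceil s_J\rceil^2$ others, so any $R$ translates include $K$ disjoint ones. Hence
$$\mathbb P(z\text{ is bad})\le(R^{265}p_J^+)^K+R^{265}NK^4\exp(-N)\le2^{-K}. \tag{8}$$

**Lemma 4.** *Let $z$ be a site that is not bad. In $\eta^1$, every symbol due at $z$ is visible. In $\eta^0$, every symbol visible at $z$ is due.*

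*Proof.* In $\eta^1$, a regular due symbol of weight $\omega$ has a fraction of ones at least $\frac12+\Delta\omega-\Delta/4$. It is therefore visible.

For $\eta^0$, write $z=(x,t)$ and let
$$\Xi_h=\{(\tilde x,\tilde t):|\tilde x-x|\le(h_*-h)N^{10},\ t-(h_*-h)\le\tilde t\le t\}.$$
We prove by induction on $h$ that a visible symbol of age $h$ at a site $y\in\Xi_h$ is due, and that its *birth site* $y-(0,h)$ is in $\Gamma_J^0$.

Consider the due symbols of age at most $h$ whose patterns meet the pattern of this symbol. Each has its birth site in $\Gamma_J^0$. For age $0$, this follows from $\Sigma_J\subset\Sigma_k$ and $\pi+\varepsilon\le\frac12+2\delta$. For positive age, apply the induction hypothesis to its visible predecessor, which lies in $\Xi_{h-1}$.

These birth sites lie in the rectangle defining badness of $z$. So there are at most $RNK^4$ such symbols.

Suppose the given symbol, of weight $\omega$, is not due. Then those symbols cover a fraction at most $RK^4/N<\Delta/4$ of its pattern. On the rest of the pattern, $\pi\le\frac12+\Delta(\omega-1)$. By regularity, its fraction of ones is less than
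$$\tfrac12+\Delta(\omega-1)+\tfrac\Delta8+\tfrac\Delta8+\tfrac\Delta4=\tfrac12+\Delta(\omega-\tfrac12).$$
This contradicts visibility. So the symbol is due, and its birth site is in $\Gamma_J^0$ as shown above. Since $z\in\Xi_h$ for every $h\le h_*$, the lemma follows. ∎

### The initial solutions

Let $D$ be the set of sites within distance $K^3$ of a bad site. In case $\beta$, put $Z_k=\Gamma_k^\beta+[0,2]$ and $D_k=D$.

**Case 0.** Put $Y_k=Z_k\cup D$ and $E=D$. Let $\psi(v,g)=1$ iff $(g,0)$ is due at $v$, or $(g,h)$ is visible at $v+(0,h)$ for some $h$. This vanishes at times $\le t_0=-h_*$.

For $v\notin E$, Lemma 4 shows that $\psi(v,g)=1$ iff $(g,0)$ is due at $v$. In that event, every wire carrying $1$ in the evaluation at $v$ has $\psi$-value $1$. By Lemma 4 again, every site counted as a point of stream $k$ belongs to $Y_k$. Hence $\psi$ is a 0-solution.

**Case 1.** Put
$$Y_k=Z_k\setminus D,\qquad V=\Gamma_J^1,\qquad E=D\cup\{z:B(z,1)\text{ misses }V\}.$$
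Let $\psi=1$ at times $\le t_0$. At later times, let $\psi(v,g)=1$ iff $(g,0)$ is due at $v$ and $(g,h)$ is visible at $v+(0,h)$ for every $h$.

Let $v\in V\setminus E$ with $t(v)>t_0$. The condition on $\Sigma_J$ in item 3 holds at $v$. Every wire with $\psi$-value $1$ carries $1$ in the evaluation, and every tested point of $Y_k$ is counted, by Lemma 4. So $\Phi(v,g)=1$ implies that $(g,0)$ is due. Repeated use of Lemma 4 then gives $\psi(v,g)=1$. Hence $\psi$ is a 1-solution.

Both environments are good. Condition (I1) follows from the definitions, since $2N^{11}\le X$. By (8),
$$\|D\|\le K^7A\,2^{-K}\le(p_k^+)^2\qquad(J\le k\le2J).$$
Together with the estimates for $\Gamma_k^\beta$, this gives (I2) and (I3).

### Proof of the theorem

Let $\mathcal A$ be the event that a symbol with name $\mu$ is visible at some position $x$ with $|x|\le X_J$. It is increasing and depends on finitely many spins.

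Fix $\beta\in\{0,1\}$ and $t\ge0$, and put $z=(0,t)$. Lemmas 2 and 3 give good environments, with fault sets $E_j$, and $\beta$-solutions $\psi_j$ for all $j\ge J$.

Call $z$ *safe* if $B_j(z,K_j^{15})$ misses $E_j$ for every $j\ge J$. By (I2),
$$\mathbb P(z\text{ is not safe})\le\sum_{j\ge J}K_j^{31}R_j^{-1/2}\le\delta,$$
uniformly in $t$.

Suppose $z$ is safe but $\mathbf 1_{\mathcal A}(\eta_t^\beta)\ne\beta$. Then there is a wrong site $v_J\in B_J(z,K_J^6)$. In case 0, take the birth site of the visible memory symbol. In case 1, take a node within distance $1$ of $z-[0,1]$. If that node were not wrong, its memory symbol would make $\mathcal A$ occur at time $t$.

Since $z$ is safe, Lemma 2 applies at every level. It gives sites $v_j\in B_j(z,K_j^6)$, wrong for $\psi_j$, with
$$t(v_J)>t(v_{J+1})>t(v_{J+2})>\cdots.$$
This is impossible, because these times are integers greater than $t_0$.

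Therefore $\mathbb P\big(\mathbf 1_{\mathcal A}(\eta_t^\beta)\ne\beta\big)\le\delta$ for both values of $\beta$ and all $t\ge0$. ∎
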